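\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\GG{{\mathbb G}}
\def\HH{{\mathbb H}}
\def\e{\varepsilon}
\def\pa{\partial}
\def\re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Generic global existence and turbulent tori]{Generic global existence and turbulent tori for the focusing Calogero--Sutherland derivative NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper describes the generic large data dynamics of the focusing Calogero--Sutherland derivative NLS equation, a mass critical integrable equation on the circle whose smooth solutions may blow up. We prove that a dense $G_\delta$ set of smooth data, with no restriction on the mass, gives rise to global solutions. Moreover, up to a nowhere dense set, the phase space splits into two open regions. In the first one, all solutions are almost periodic. In the second one, blow up data are dense, and generic solutions are global and recurrent, while their positive Sobolev norms exceed any prescribed growth rate along a sequence of times. The second region contains data of mass $m$ if and only if $m>1$.
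\end{abstract}
\maketitle

\section{Introduction}
\subsection{The Calogero--Sutherland derivative NLS equation}
This paper is concerned with large solutions of
\begin{equation}\label{CS}
i\pa_tu+\pa_x^2u+2u\,D\Pi(|u|^2)=0\ ,\qquad D:=-i\pa_x\ ,
\end{equation}
on $\T:=\R/2\pi\Z$. Here $\Pi$ is the orthogonal projector onto the Hardy space $L^2_+$, the closed span of the functions $z^n$, $n\ge0$, where $z={\rm e}^{ix}$. The unknown $u(t)$ belongs to $L^2_+$. We write
$$(f|g):=\int_0^{2\pi}f\overline g\,\frac{dx}{2\pi}\ ,\quad H^s_+:=H^s(\T)\cap L^2_+\ ,\quad C^\infty_+:=\bigcap_sH^s_+\ ,$$
and we call $\|u\|^2:=(u|u)$ the mass of $u$. Equation \eqref{CS} arises as a continuum limit of the Calogero--Sutherland particle system \cite{ABW}. Its analysis was initiated by G\'erard and Lenzmann \cite{GL1} on the line, and by Badreddine \cite{B1} on the circle.

We shall use the following facts from \cite{B1}. Equation \eqref{CS} is locally well posed in $H^2_+$, on a time interval which depends only on a bound for the $H^2$ norm of the datum $u_0$, and the mass is conserved. We denote by $(-T_-,T_+)$, $T_\pm=T_\pm(u_0)$, the maximal interval of existence. Let $T_u$ be the multiplication by $u$ on $L^2_+$, let $S:=T_z$ be the shift, and set
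$$L_u:=D-T_uT_u^*\ .$$
This Lax operator is selfadjoint with domain $H^1_+$, is bounded from below by $-\|u\|_{L^\infty}^2$, and has a compact resolvent. On its interval of existence, the solution is given by the explicit formula
\begin{equation}\label{explicit}
\hat u(t,n)=\big(u_0\,\big|\,(SV_t)^n1\big)\ ,\qquad V_t=V_t(u_0):={\rm e}^{it(1+2L_{u_0})}\ .
\end{equation}
No smallness is involved in \eqref{explicit}. Indeed, with $P_u:=-iD^2+2iT_uDT_u^*$, it is a consequence of the identities
$$\frac{dL_u}{dt}=[P_u,L_u]\ ,\quad \pa_tu=P_uu\ ,\quad P_u1=0\ ,\quad [S^*,P_u]=-i(1+2L_u)S^*\ .$$

\subsection{The invariant tori}
Given $u\in C^\infty_+$, let $\GG(u)$ be the group of unitary operators which are functions of $L_u$. An element of $\GG(u)$ is a choice of one angle for each eigenvalue, so that $\GG(u)$, endowed with the strong topology, is a compact infinite dimensional torus. We denote by $\HH(u)$ the closure of $\{V_t(u),\ t\in\R\}$ in $\GG(u)$. For $V\in\GG(u)$, the vectors $(SV)^n1$ are orthonormal, and we set
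$$u_V:=\sum_{n=0}^\infty\big(u\,\big|\,(SV)^n1\big)\,z^n\in L^2_+\ .$$
We say that $V$ is \emph{singular} if $SV$ has an eigenvector, and \emph{regular} otherwise. Since $S$ has no eigenvector, $V=I$ is regular.

By \eqref{explicit}, the dynamics is the image of a linear flow on a compact torus. However, this does not prevent the formation of singularities.

\begin{theorem}[\cite{B1}, \cite{CL}]\label{known}
If $u_0\in C^\infty_+$ and $\|u_0\|^2<1$, the solution of \eqref{CS} is global and bounded in every $H^s$. For every $m\in(1,2)$, there exists $u_0\in C^\infty_+$ of mass $m$ such that $T_+(u_0)<\infty$.
\end{theorem}

The second statement is due to Chen and Lenzmann \cite{CL}, and concerns a special family of rational data. They also prove that these particular solutions are unstable, and they exhibit global rational solutions of arbitrarily large mass. On the line, multisolitons have unbounded Sobolev norms \cite{GL1}, unbounded solutions exist just above the threshold mass \cite{HK}, and smooth solutions may blow up \cite{KKK}.

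These results leave two questions open on the circle. Is a typical large solution global, or is there a stable blow up mechanism? And do there exist turbulent solutions, namely global smooth solutions with unbounded Sobolev norms? The latter is Bourgain's question \cite{Bo} for \eqref{CS}. It has a positive answer for generic solutions of the cubic Szeg\H{o} equation \cite{GG1}, which has no dispersion, and particular turbulent solutions were recently constructed for the cubic half--wave and Schr\"odinger equations on tori \cite{C1,C2}. Our purpose is to answer both questions.

\subsection{Overview of the results}
We first show that no blow up mechanism is stable, whatever the mass.

\begin{theorem}\label{global}
The set $\mathscr G$ of data $u_0\in C^\infty_+$ such that $T_+=T_-=\infty$ is a dense $G_\delta$ subset of $C^\infty_+$.
\end{theorem}

The next result describes the long time behaviour of generic solutions.

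\begin{theorem}\label{regimes}
There exist two disjoint open subsets $\mathscr A$ and $\Omega$ of $C^\infty_+$, whose union is dense, with the following properties.
\begin{enumerate}
\item For every $u_0\in\mathscr A$, the solution is global and almost periodic with values in every $H^s$.
\item The data such that $T_+<\infty$ are dense in $\Omega$.
\item For every continuous function $\varphi:[0,\infty)\to[1,\infty)$, there is a dense $G_\delta$ subset of $\Omega$ on which the solution is global and satisfies, for every $s>0$,
$$\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{\varphi(t)}=+\infty\ ,\qquad \liminf_{t\to+\infty}\|u(t)-u_0\|_{H^s}=0\ .$$
\end{enumerate}
\end{theorem}

Of course, this is useful only if $\Omega$ is not empty. Our third result determines exactly the masses of its elements.

\begin{theorem}\label{threshold}
If $u_0\in C^\infty_+$ and $\|u_0\|^2\le1$, the solution is global and almost periodic with values in every $H^s$, and $u_0\notin\Omega$. For every $m>1$, both $\mathscr A$ and $\Omega$ contain data of mass $m$. More precisely, $\mathscr A$ contains every $u_0\in C^\infty_+$ such that $\|u_0\|^2-|\hat u_0(0)|^2<1$, and $\Omega$ contains a polynomial
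$$\alpha+\beta{\rm e}^{ix}+\gamma{\rm e}^{inx}\ ,\qquad \alpha^2+\beta^2+\gamma^2=m\ .$$
\end{theorem}

Thus turbulence is generic in a neighbourhood of some trigonometric polynomials, and the Sobolev norms of global solutions obey no universal growth bound. This is in contrast with the cubic Szeg\H{o} equation, where the growth is at most exponential \cite{GG1}.

The guiding idea comes from the work of G\'erard and Grellier \cite{GG2} on the tori of the cubic Szeg\H{o} equation. They observe that smooth and singular points may lie on the same compact torus, that the frequencies of a generic datum are rationally independent, and that the density of the trajectories then forces an alternative on the whole torus. In \cite{GG2}, this is used to deduce the existence of singular points from the growth of Sobolev norms. Here we argue in the opposite direction: we construct singular points by algebraic means, and we infer blow up and turbulence. The alternative takes the following form.

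\begin{lemma}\label{alternative}
Let $u_0\in C^\infty_+$.
\begin{itemize}
\item Either every element of $\HH(u_0)$ is regular. Then the solution is global and almost periodic with values in every $H^s$.
\item Or $\HH(u_0)$ contains a singular element. Then the solution is unbounded on $[0,T_+)$ in $H^s$ for every $s>0$, and $u_0$ is a limit in $C^\infty_+$ of data which blow up in finite positive time.
\end{itemize}
In both cases, if $T_+=\infty$, then $u(t_j)\to u_0$ in $C^\infty_+$ for some sequence $t_j\to+\infty$.
\end{lemma}

In particular, unlike on the line, no Sobolev norm of a global smooth solution can tend to infinity.

\subsection{Open problems}
Genericity is understood here in the sense of Baire. We do not know whether the blow up data are negligible for nondegenerate Gaussian measures on $C^\infty_+$, nor what the almost sure growth rate in $\Omega$ is. It would also be interesting to describe $\Omega$ by inequalities on the eigenvalues of $L_u$. Finally, our proof of Theorem \ref{global} does not extend to the line, where multisolitons have a quantised mass and therefore are not dense.

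\subsection{Organisation of the paper}
Section \ref{points} relates singular elements to a loss of mass, and contains the proof of Lemma \ref{alternative}. Theorem \ref{global} is proved in Section \ref{generic}, by counting the dimension of the set of rational blow up data. Theorem \ref{regimes} follows in Section \ref{two} from a category argument. In Section \ref{examples}, we give an open condition under which a torus contains a singular element, and we prove Theorem \ref{threshold}. This condition is checked on an example in Appendix \ref{bessel}.

\section{Regular and singular points of the tori}\label{points}
The goal of this section is Lemma \ref{alternative}. Fix $u\in C^\infty_+$ and $V\in\GG(u)$, and set
$$L:=L_u\ ,\qquad \Sigma:=SV\ ,\qquad v:=u_V\ .$$
The domain of $L^k$ is $H^k_+$, so that $V$, $\Sigma$ and $\Sigma^*$ preserve $C^\infty_+$. From $S(D+1)S^*=D$, $ST_u=T_uS$ and $SS^*=I-(\,\cdot\,|1)1$, we get $S(L+1)S^*=L+(\,\cdot\,|u)u$. Since $V$ commutes with $L$,
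\begin{equation}\label{key}
\Sigma(L+1)\Sigma^*=L+(\,\cdot\,|u)u\ .
\end{equation}

The operator $\Sigma$ is an isometry with $\ker\Sigma^*=\C1$. Define an isometry $W$ of $L^2_+$ by $Wz^n:=\Sigma^n1$. Then
$$\Sigma W=WS\ ,\qquad \Sigma^*W=WS^*\ ,\qquad v=W^*u\ .$$
By \eqref{key}, the operator $A:=W^*LW$ satisfies $Ap=S(A+1)S^*p-(p|v)v$ for every polynomial $p$. An induction on the degree yields
\begin{equation}\label{poly}
W^*LWp=Dp-v\,\Pi(\overline vp)\ ,\qquad p\in\C[z]\ .
\end{equation}
Identity \eqref{key} also gives, for $f\in C^\infty_+$,
$$(L\Sigma^*f|\Sigma^*f)+\|\Sigma^*f\|^2=(Lf|f)+|(f|u)|^2\ .$$
Apply this to $\Sigma^{*n}f$, sum over $0\le n<M$, and use the lower bound on $L$. We obtain
\begin{equation}\label{sum}
\sum_{n=1}^M\|\Sigma^{*n}f\|^2\le(Lf|f)+\|u\|_{L^\infty}^2\|f\|^2+\sum_{n=0}^{M-1}|(\Sigma^{*n}f|u)|^2\ .
\end{equation}

\subsection{Loss of mass}
Let $\mathscr N$ be the orthogonal complement of the range of $W$. By the Wold decomposition, $\mathscr N=\bigcap_n{\rm Ran}\,\Sigma^n$ reduces $\Sigma$, the restriction of $\Sigma$ to $\mathscr N$ is unitary, and $\Sigma^{*n}\to0$ strongly on $\mathscr N^\perp$. The relevance of this unitary part to explicit formulae such as \eqref{explicit} comes from the stability principle of G\'erard and Lenzmann \cite{GL2}, see also \cite{CL}. We need the following quantitative version.

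\begin{lemma}\label{loss}
The space $\mathscr N$ has a finite orthonormal basis $g_1,\dots,g_k$ such that
$$\Sigma g_j=\zeta_jg_j\ ,\qquad |(u|g_j)|\ge1\ ,$$
where the $\zeta_j$ are distinct points of the unit circle. If $V$ is regular, then $W$ is unitary and $\|v\|=\|u\|$. If $V$ is singular, then $\|v\|^2\le\|u\|^2-1$.
\end{lemma}
\begin{proof}
Let $P$ and $P_\zeta$ be the orthogonal projectors onto $\mathscr N$ and onto $\ker(\Sigma-\zeta)\subset\mathscr N$. Up to a term tending to $0$, $(\Sigma^{*n}f|u)$ is the $n$-th Fourier coefficient of a complex measure on the circle whose atoms are the numbers $(P_\zeta f|u)$. Divide \eqref{sum} by $M$ and let $M\to\infty$. By Wiener's theorem,
$$\|Pf\|^2\le\sum_\zeta|(P_\zeta f|u)|^2\ .$$
By density, this holds for every $f\in L^2_+$. Hence $\mathscr N$ is spanned by eigenvectors, and every eigenvector $g$ satisfies $\|g\|\le|(g|u)|$. Consequently the eigenspaces are one dimensional, and there are at most $\|u\|^2$ of them. It remains to notice that $\|v\|^2=\|u\|^2-\|Pu\|^2$.
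\end{proof}

\subsection{Smoothness at regular points}
As in \cite{GL1,KLV}, compactness in $L^2$ is enough to control all the Sobolev norms.

\begin{lemma}\label{regular}
Assume that $V$ is regular. Then $v\in C^\infty_+$ and $L_v=W^*L_uW$. Furthermore, if $u_j\to u$ in $C^\infty_+$ and if $V^{(j)}\in\GG(u_j)$ converges strongly to $V$, then $V^{(j)}$ is regular for $j$ large enough, and $(u_j)_{V^{(j)}}\to v$ in $C^\infty_+$.
\end{lemma}
\begin{proof}
Choose $K$ such that $v^K:=\sum_{n\le K}\hat v(n)z^n$ satisfies $\|v-v^K\|\le\frac12$. Let $f\in C^\infty_+$ and $F:=W^*f$. Since $W$ is unitary, $\|\Sigma^{*n}f\|=\|S^{*n}F\|$, and
$$|(\Sigma^{*n}f|u)|^2=|(S^{*n}F|v)|^2\le\frac12\|S^{*n}F\|^2+2\big|\big(F\,\overline{v^K}\,\big|\,z^n\big)\big|^2\ .$$
We insert this into \eqref{sum}, use $\|v^K\|_{L^\infty}^2\le(K+1)\|u\|^2$, and let $M\to\infty$. This gives
$$\frac12\sum_{n\ge1}n|\hat F(n)|^2\le(Lf|f)+\Big(\|u\|_{L^\infty}^2+\frac12+2(K+1)\|u\|^2\Big)\|f\|^2\ .$$
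Thus $W^*$ maps $C^\infty_+$ continuously into $H^{1/2}_+\subset L^6$. In particular $v=W^*u\in L^6$. Taking the inner product of \eqref{poly} with $F$, we infer
\begin{equation}\label{boot}
DF=W^*Lf+v\,\Pi(\overline vF)\ .
\end{equation}
Since $\Pi$ is bounded on $L^3$, the right hand side belongs to $L^2$, so $W^*$ maps $C^\infty_+$ into $H^1_+$. As $H^k$ is an algebra for $k\ge1$, \eqref{boot} shows by induction that $W^*$ maps $C^\infty_+$ into every $H^k_+$. Hence $v\in C^\infty_+$, and each of its Sobolev norms is bounded in terms of $K$ and of a Sobolev norm of $u$. By \eqref{poly}, the selfadjoint operators $W^*LW$ and $L_v$ coincide on $\C[z]$, which is a core for $L_v$. Therefore they are equal.

Set $v_j:=(u_j)_{V^{(j)}}$. This sequence is bounded in $L^2$, and its Fourier coefficients converge to those of $v$. Hence
$$\|u\|=\|v\|\le\liminf\|v_j\|\le\limsup\|v_j\|\le\|u\|\ .$$
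By Lemma \ref{loss}, $V^{(j)}$ is regular for large $j$. Moreover $v_j\to v$ strongly in $L^2$, so that $K$ can be chosen independently of $j$. By the first part, $(v_j)$ is bounded in every $H^k$ for large $j$, hence it converges in $C^\infty_+$.
\end{proof}

We now return to the equation. Duhamel's formula shows that $(t,u_0)\mapsto V_t(u_0)$ is strongly continuous on $\R\times C^\infty_+$.

\begin{lemma}\label{lifespan}
Let $u_0\in C^\infty_+$.
\begin{enumerate}
\item For $-T_-<t<T_+$, $V_t$ is regular. If $T_\pm<\infty$, then $V_{\pm T_\pm}$ is singular.
\item If $t_j\in(-T_-,T_+)$ and $V_{t_j}$ converges to a singular element, then $\|u(t_j)\|_{H^s}\to\infty$ for every $s>0$.
\item The functions $T_\pm$ are lower semicontinuous on $C^\infty_+$, and $(t,u_0)\mapsto u(t)\in C^\infty_+$ is continuous on its domain.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{explicit}, $u(t)=(u_0)_{V_t}$. The conservation of mass and Lemma \ref{loss} imply that $V_t$ is regular. If $T_+$ were finite and $V_{T_+}$ regular, then $u(t)$ would converge in $C^\infty_+$ as $t\to T_+$ by Lemma \ref{regular}, and the solution could be continued. The same applies to $T_-$, whence (1).

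In case (2), $u(t_j)$ converges weakly to a function of strictly smaller mass. By Rellich's theorem, no subsequence can be bounded in $H^s$.

Finally, suppose that $u_j\to u_0$ and $T_+(u_j)\to T<T_+(u_0)$. Then the singular elements $V_{T_+(u_j)}(u_j)$ converge to the regular element $V_T(u_0)$, which contradicts Lemma \ref{regular}. The case of $T_-$ is similar, and the continuity of the flow follows from the same lemma.
\end{proof}

\subsection{Proof of Lemma \ref{alternative}}
Since $\HH(u_0)$ is compact and metrisable, there are integers $n_j$ such that $V_{n_j}$ converges and $n_{j+1}-n_j\to+\infty$. Then $V_{n_{j+1}-n_j}\to I$. It follows that every element of $\HH(u_0)$ is the limit of $V_{t_j}$ for some $t_j\to+\infty$. Applying this to $I$ and using Lemma \ref{regular}, we get the last assertion.

If every element of $\HH(u_0)$ is regular, the solution is global by Lemma \ref{lifespan}. The map $V\mapsto(u_0)_V$ is continuous from the compact group $\HH(u_0)$ to $C^\infty_+$, so that $t\mapsto(u_0)_{V_t}$ is almost periodic.

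Otherwise, let $V\in\HH(u_0)$ be singular, and choose $t_j\to+\infty$ such that $V_{t_j}\to V$. Whether $T_+$ is finite or not, the solution is unbounded by Lemma \ref{lifespan}. Set
$$V^{(j)}:=VV_{-t_j}\ ,\qquad v_j:=(u_0)_{V^{(j)}}\ .$$
Since $V^{(j)}\to I$, Lemma \ref{regular} shows that $V^{(j)}$ is regular for large $j$, and that $v_j\to u_0$ in $C^\infty_+$. The associated unitary operator $W_j$ satisfies $S=W_j^*SV^{(j)}W_j$ and $L_{v_j}=W_j^*L_{u_0}W_j$. Therefore
$$S\,V_{t_j}(v_j)=W_j^*\,SV^{(j)}V_{t_j}(u_0)\,W_j=W_j^*\,SV\,W_j\ .$$
This operator has an eigenvector, so $T_+(v_j)\le t_j$ by Lemma \ref{lifespan}. \qed

\section{Generic global existence}\label{generic}
We turn to Theorem \ref{global}. By Lemma \ref{lifespan}, $\mathscr G$ is a $G_\delta$ set, so only its density has to be proved. For this we use finite gap data, which were introduced for \eqref{CS} in \cite{B2}. We derive the few properties that we need.

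\subsection{Background on finite gap data}
For $N\ge0$, let $\C_N[z]$ be the space of polynomials of degree at most $N$. Let $\mathscr Q_N$ be the set of $q\in\C_N[z]$ such that $q(0)=1$ and $q$ has no zero in the closed unit disc. We regard it as an open subset of $\C^N$. The formula $\theta=z^N\overline q/q$, $q\in\mathscr Q_N$, describes all the Blaschke products of degree $N$, up to unimodular constants. It is classical that
\begin{equation}\label{model}
\begin{gathered}
K_\theta:=(\theta L^2_+)^\perp=\frac{\C_{N-1}[z]}{q}\ ,\qquad K_{z\theta}=\frac{\C_N[z]}q\ ,\\
q(z)=\det\big(I-zS^*|_{K_\theta}\big)\ .
\end{gathered}
\end{equation}
We say that $u$ has \emph{type} $(q,c)\in\mathscr Q_N\times\R$ if
\begin{equation}\label{type}
u\in\frac{\C_N[z]}q\quad\text{and}\quad |u|^2=c-2\re\frac{zq'}q\ \text{ on the unit circle.}
\end{equation}
In this case $c=\|u\|^2$. For every $u\in K_{z\theta}$, we have $\overline u\theta\in L^2_+$, hence
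$$L_u(z^n\theta)=\Big(n+N-2\re\frac{zq'}q-|u|^2\Big)z^n\theta\ ,\qquad n\ge0\ .$$
Consequently, $u\in K_{z\theta}$ has type $(q,c)$ if and only if $L_u\theta=(N-c)\theta$. All the $z^n\theta$ are then eigenfunctions of $L_u$, and $K_\theta$ is invariant under $L_u$.

\begin{proposition}\label{null}
For $N\ge1$, let $\mathscr E_N$ be the set of $(q,c)\in\mathscr Q_N\times\R$ such that some function of type $(q,c)$ does not belong to $\mathscr G$. Then $\mathscr E_N$ has Lebesgue measure $0$.
\end{proposition}

Taking this proposition for granted, let us complete the proof of Theorem \ref{global}. It is enough to approximate a polynomial $u$ with simple zeros, none of which lies at the origin or on the unit circle. Write, on the circle,
$$|u|^2=c+2\re(zh')\ ,$$
where $h$ is a polynomial with $h(0)=0$. Perturbing slightly the Taylor polynomials of ${\rm e}^{-h}$, we find, for large $N$, pairs $(q_N,c_N)\in(\mathscr Q_N\times\R)\setminus\mathscr E_N$ such that $c_N\to c$ and $q_N\to{\rm e}^{-h}$ locally uniformly on $\C$. With the notation $f^\sharp(z):=\overline{f(1/\overline z)}$, we have
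$$\rho_N:=c_N-\frac{zq_N'}{q_N}-\Big(\frac{zq_N'}{q_N}\Big)^\sharp\longrightarrow uu^\sharp$$
locally uniformly on $\C\setminus\{0\}$. For large $N$, $|q_N|^2\rho_N$ is thus a positive trigonometric polynomial of degree at most $N$. By the Fej\'er--Riesz theorem, $\rho_N=O_NO_N^\sharp$, where $O_N\in\C_N[z]/q_N$ has no zero in the closed disc and $O_N(0)>0$. Since $\log\rho_N\to\log|u|^2$ in $C^\infty(\T)$, the outer functions $O_N$ converge in $C^\infty_+$ to the outer factor $O$ in
$$u=\omega\,O\prod_j\frac{z-a_j}{1-\overline{a_j}z}\ ,\qquad |\omega|=1\ ,\quad 0<|a_j|<1\ .$$
By Hurwitz's theorem, $\rho_N$ has zeros $a_{j,N}\to a_j$. They are not zeros of $O_N$, so $O_N$ vanishes at the distinct points $1/\overline{a_{j,N}}$. Therefore
$$u_N:=\omega\,O_N\prod_j\frac{z-a_{j,N}}{1-\overline{a_{j,N}}z}$$
belongs to $\C_N[z]/q_N$ and has type $(q_N,c_N)$. Hence $u_N\in\mathscr G$, and $u_N\to u$ in $C^\infty_+$. Theorem \ref{global} follows.

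\subsection{Proof of Proposition \ref{null}}
We shall recover $(q,c)$, which ranges in a space of dimension $2N+1$, from at most $2N$ real parameters describing the blow up. Discarding a null set, we may assume that $c$ is not an integer.

Let $u\notin\mathscr G$ have type $(q,c)$. By Lemma \ref{lifespan}, $V=V_t(u)$ is singular for some $t\in\R$. We use the notation of Section \ref{points}, with $k\ge1$ in Lemma \ref{loss}.

\smallskip\noindent
\emph{Step 1. The eigenvectors of $\Sigma$.} The vector $\Sigma(z^n\theta)$ is a unimodular multiple of $z^{n+1}\theta$. Hence $|(g_j|z^n\theta)|$ does not depend on $n$, and must vanish. Thus $g_j\in K_\theta$. In particular $g_j$ is smooth, and $k\le N$. Applying \eqref{key} to $g_j$, we get
\begin{equation}\label{Lg}
(\overline{\zeta_j}\Sigma-1)Lg_j=(g_j|u)u-g_j\ .
\end{equation}
The left hand side is orthogonal to $g_j$, so $|(g_j|u)|=1$. We choose the phase of $g_j$ so that $(g_j|u)=1$. Then $\|v\|^2=c-k$, hence $v\ne0$. Write
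$$Lg_j=Ww_j+\sum_{i=1}^k\ell_{ij}g_i\ ,\qquad w_j\in L^2_+\ .$$
Equation \eqref{Lg} gives
\begin{equation}\label{entries}
w_j=\frac{v}{\overline{\zeta_j}z-1}\ ,\qquad \ell_{ij}=\frac1{\overline{\zeta_j}\zeta_i-1}\quad(i\ne j)\ .
\end{equation}
We set $p_j:=\ell_{jj}\in\R$.

\smallskip\noindent
\emph{Step 2. The function $v$.} The space $\theta L^2_+$ is invariant under $\Sigma$, and is contained in the range of $W$, with codimension $N-k$. By Beurling's theorem,
$$\theta L^2_+=W(\theta_1L^2_+)\ ,\qquad \theta_1=z^{N-k}\,\overline{q_1}/q_1\ ,\quad q_1\in\mathscr Q_{N-k}\ .$$
Applying $\Sigma$, we get $z\theta L^2_+=W(z\theta_1L^2_+)$. It follows that $W\theta_1$ is a multiple of $\theta$, that
$$K_\theta=WK_{\theta_1}\oplus\mathscr N\ ,$$
and that $v=W^*u\in K_{z\theta_1}$. Thus $v=Q/q_1$ with $Q\in\C_{N-k}[z]\setminus\{0\}$.

If $f\in K_{z\theta_1}$, then both $f$ and $Wf\in K_{z\theta}$ are smooth, and \eqref{poly} implies by duality that $W^*LWf=L_vf$. In particular $L_v\theta_1=(N-c)\theta_1$, so that $v$ has type $(q_1,c-k)$. Moreover, since $w_j\in L^2$, \eqref{entries} forces
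$$Q(\zeta_j)=0\ ,\qquad j=1,\dots,k\ .$$
Multiplying $u$ by a unimodular constant does not change $q$, $c$, $L$ or $\Sigma$, and multiplies $v$ by the same constant. Hence we may assume that $Q$ is \emph{normalised}, in the sense that its first nonzero coefficient is positive.

\smallskip\noindent
\emph{Step 3. Reconstruction of $(q,c)$.} Identify $K_\theta$ with $K_{\theta_1}\oplus\C^k$. The restrictions of $L$ and $\Sigma^*$ to $K_\theta$ become
$$\Lambda=\begin{pmatrix}L_v&w\\ w^*&(\ell_{ij})\end{pmatrix}\ ,\qquad M=\begin{pmatrix}S^*&0\\0&{\rm diag}(\overline{\zeta_j})\end{pmatrix}\ ,$$
where $w$ maps $\xi\in\C^k$ to $\sum_j\xi_jw_j$. Since $S^*=V_t\Sigma^*$, \eqref{model} yields
$$q(z)=\det\big(I-z\,{\rm e}^{it(1+2\Lambda)}M\big)\ ,\qquad c=k+\|Q/q_1\|^2\ .$$
We write these formulae as $(q,c)=\Psi_k(q_1,Q,\zeta,p,t)$. They make sense for all $q_1\in\mathscr Q_{N-k}$, $Q\in\C_{N-k}[z]$, $p\in\R^k$, $t\in\R$ and all distinct unimodular $\zeta_1,\dots,\zeta_k$, provided that $L_v$ is replaced by its compression to $K_{\theta_1}$, and $Q$ by $Q-Q(\zeta_j)$ in the definition of $w_j$. Writing the matrices in the basis $(z^n/q_1)_{0\le n<N-k}$, we see that $\Psi_k$ is a smooth map from this manifold to $\C^N\times\R$.

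\smallskip\noindent
\emph{Step 4. Counting the parameters.} Let $\mathscr P_k$ be the set of those $(q_1,Q,\zeta,p)$ such that $Q$ is nonzero, normalised and vanishes at every $\zeta_j$, and such that $Q/q_1$ has type $(q_1,c_1)$ for some $c_1\in\R$. By the Tarski--Seidenberg theorem, $\mathscr P_k$ is semialgebraic.

We claim that the projection $(q_1,Q,\zeta,p)\mapsto(q_1,p)$ has finite fibres on $\mathscr P_k$. Indeed, since $Q$ vanishes somewhere on the circle, \eqref{type} imposes
$$c_1=\max_{|z|=1}\,2\re\frac{zq_1'}{q_1}\ .$$
Hence $q_1$ determines $QQ^\sharp$. This leaves finitely many choices for the normalised polynomial $Q$, and then for $\zeta$.

Consequently, see e.g.\ \cite{BCR}, $\mathscr P_k$ is a finite union of smooth submanifolds of dimension at most $2(N-k)+k\le2N-1$. The set $\Psi_k(\mathscr P_k\times\R)$ is therefore negligible in $\C^N\times\R$. Taking the union over $k=1,\dots,N$ ends the proof. \qed

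\section{The two regimes}\label{two}
We can now prove Theorem \ref{regimes}. Let $\mathscr B$ be the set of $u_0\in C^\infty_+$ such that $T_+(u_0)<\infty$, and define
$$\mathscr A:=C^\infty_+\setminus\overline{\mathscr B}\ ,\qquad \Omega:=\text{interior of }\overline{\mathscr B}\ .$$
The complement of $\mathscr A\cup\Omega$ is the boundary of a closed set, so it is nowhere dense. Property (1) follows from Lemma \ref{alternative}, and property (2) from the definition of $\Omega$.

As for (3), let $\mathscr U_n$, $n\ge1$, be the set of $u_0\in C^\infty_+$ such that
$$\|u(t)\|_{H^{1/n}}>n\,\varphi(t)\quad\text{for some }t\in(0,T_+)\ .$$
By Lemma \ref{lifespan}, $\mathscr U_n$ is open and contains $\mathscr B$. Hence $\mathscr U_n\cap\Omega$ is dense in $\Omega$. By Theorem \ref{global} and Baire's theorem,
$$\Omega\cap\mathscr G\cap\bigcap_{n\ge1}\mathscr U_n$$
is a dense $G_\delta$ subset of $\Omega$. If $u_0$ belongs to this set, the solution is global, and there are times $t_n>0$ such that $\|u(t_n)\|_{H^s}>n\,\varphi(t_n)$ whenever $n\ge1/s$. Since $\|u(t)\|_{H^1}$ is locally bounded and $\varphi\ge1$, we have $t_n\to+\infty$. This is the first claim in (3). The second one is the last assertion of Lemma \ref{alternative}. \qed

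\section{Examples of turbulent tori}\label{examples}
This section contains the proof of Theorem \ref{threshold}.

\subsection{Tori without singular points}
Let $u\in C^\infty_+$, and assume that $V\in\GG(u)$ is singular. Since $u$ and $u_V$ have the same mean value, Lemma \ref{loss} gives
$$\|u\|^2-|\hat u(0)|^2\ge1\ .$$
This inequality therefore holds on $\overline{\mathscr B}$, which proves the statement about $\mathscr A$. As $\Omega$ is open, it also shows that the elements of $\Omega$ have mass larger than $1$.

Assume moreover that $\|u\|\le1$. By Lemma \ref{loss}, $\|u\|=1$ and $u$ is a multiple of $g_1$. Applying \eqref{key} to $u$, we find $\Sigma(L+1)u=\zeta_1(L+1)u$. Since the eigenspaces of $\Sigma$ are one dimensional, $u$ is an eigenvector of $L$. It is then an eigenvector of $V$, and of $S=\Sigma V^*$, which is absurd. Thus $\GG(u)$ has no singular element if $\|u\|\le1$, and the first case of Lemma \ref{alternative} applies.

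\subsection{Creating a singular point with two angles}
Assume that the two lowest eigenvalues of $L_u$ are simple, and let $f_0,f_1$ be corresponding normalised eigenfunctions, $f_0$ being the ground state. Set
$$G:=f_0\overline{f_1}\ ,\quad G_+:=\Pi G\ ,\quad G_-:=G-G_+\ ,\quad \Delta_u:=|G_+|^2-|G_-|^2\ .$$
The smooth function $\Delta_u$ does not depend on the phases of $f_0$ and $f_1$.

\begin{lemma}\label{angles}
If $\Delta_u$ vanishes at some point $\zeta$ of the unit circle, then $\GG(u)$ contains a singular element.
\end{lemma}
\begin{proof}
Set $F:=f_1(\zeta)f_0-f_0(\zeta)f_1$ if $f_0(\zeta)\ne0$, and $F:=f_0$ otherwise. Then $F\ne0$ and $F(\zeta)=0$, so that
$$F=Sh-\zeta h$$
for some nonzero $h\in C^\infty_+$. We claim that
\begin{equation}\label{moduli}
|(h|f_1)|=|(Sh|f_1)|\ .
\end{equation}
This is clear if $F=f_0$. In the other case, a telescopic summation gives
$$X:=(Sh|f_1)=\sum_{n\ge0}\zeta^n(F|z^nf_1)=f_1(\zeta)G_+(\zeta)-f_0(\zeta)\,\Pi(|f_1|^2)(\zeta)\ ,$$
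while $\zeta(h|f_1)=X-(F|f_1)=X+f_0(\zeta)$. Since $2\re\Pi(|f_1|^2)=|f_1|^2+1$, we obtain, all functions being evaluated at $\zeta$,
$$|X+f_0|^2-|X|^2=|f_0|^2+2\re(X\overline{f_0})=2\re(\overline GG_+)-|G|^2=\Delta_u(\zeta)\ .$$
This proves \eqref{moduli}.

The vectors $Sh$ and $\zeta h$ have the same norm, and the same projection onto $\{f_0,f_1\}^\perp$. Hence \eqref{moduli} also holds with $f_0$ in place of $f_1$. By choosing the two angles attached to $f_0$ and $f_1$, we thus find $V\in\GG(u)$, equal to the identity on $\{f_0,f_1\}^\perp$, such that $VSh=\zeta h$. Then $SV(Sh)=\zeta Sh$.
\end{proof}

Let $\mathscr O$ be the set of $u\in C^\infty_+$ such that the two lowest eigenvalues of $L_u$ are simple, and $\Delta_u$ takes both positive and negative values. The next lemma shows in particular that $\mathscr O$ is open.

\begin{lemma}\label{continuity}
Let $u_j,u\in C^\infty_+$ be such that $(u_j)$ is bounded in $L^\infty$ and $T_{u_j}T_{u_j}^*\to T_uT_u^*$ in the weak operator topology. If the two lowest eigenvalues of $L_u$ are simple, the same is true of $L_{u_j}$ for large $j$, and $\Delta_{u_j}\to\Delta_u$ uniformly.
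\end{lemma}
\begin{proof}
Fix a large $\kappa>0$. Since $R:=(D+\kappa)^{-1/2}$ is compact,
$$(L_{u_j}+\kappa)^{-1}=R\,\big(I-RT_{u_j}T_{u_j}^*R\big)^{-1}R$$
converges to $(L_u+\kappa)^{-1}$ in norm. This gives the simplicity of the two eigenvalues and, for a suitable choice of phases, the convergence of the eigenfunctions in $L^2$. By the eigenvalue equation, they are bounded in $H^1$. Hence they converge in the Wiener algebra, on which $\Pi$ is bounded.
\end{proof}

\subsection{Filling the torus}
The singular element of Lemma \ref{angles} belongs to $\GG(u)$, whereas Lemma \ref{alternative} requires an element of $\HH(u)$. As in \cite{GG2}, we close this gap by rational independence.

\begin{lemma}\label{kronecker}
The set of $u$ such that $\HH(u)=\GG(u)$ is dense in $C^\infty_+$.
\end{lemma}
\begin{proof}
The functions $u$ such that the numbers $|\hat u(n)|^2$, $n\ge0$, are linearly independent over $\Q$ are dense in $C^\infty_+$. Fix such a function. By Rellich's theorem on analytic families \cite[Theorem VII.3.9]{K}, the eigenvalues of $D-\sigma T_uT_u^*$, repeated according to multiplicity, are given by real analytic functions $\nu_n(\sigma)$ of $\sigma\in\R$, with
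$$\nu_n(0)=n\ ,\qquad \nu_n'(0)=-\|T_u^*z^n\|^2=-\sum_{j=0}^n|\hat u(j)|^2\ .$$
These derivatives are linearly independent over $\Q$. Hence every nontrivial finite combination of the functions $1+2\nu_n$ with integer coefficients is nonconstant, and has at most countably many zeros. For $\sigma>0$ outside a countable set, the eigenvalues of $1+2L_{\sqrt\sigma u}$ are therefore linearly independent over $\Q$, and $\HH(\sqrt\sigma u)=\GG(\sqrt\sigma u)$ by Kronecker's theorem. We conclude by letting $\sigma\to1$.
\end{proof}

By Lemmas \ref{angles} and \ref{kronecker}, the second case of Lemma \ref{alternative} occurs on a dense subset of the open set $\mathscr O$. Hence $\mathscr O\subset\overline{\mathscr B}$, and therefore
$$\mathscr O\subset\Omega\ .$$
It remains to find elements of $\mathscr O$. The following result is proved in the appendix.

\begin{proposition}\label{example}
For every $m>1$, there exist $\alpha,\beta>0$ such that $\alpha^2+\beta^2<m$ and $\alpha+\beta z\in\mathscr O$.
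\end{proposition}

Let $u=\alpha+\beta z$ be given by this proposition. Set $\gamma:=(m-\alpha^2-\beta^2)^{1/2}$ and $u_n:=u+\gamma z^n$ for $n\ge2$. Then $u_n$ has mass $m$, and
$$T_{u_n}T_{u_n}^*-T_uT_u^*=\gamma\,(S^nT_u^*+T_uS^{*n})+\gamma^2S^nS^{*n}$$
tends weakly to $0$. By Lemma \ref{continuity}, $u_n\in\mathscr O\subset\Omega$ for $n$ large enough. Theorem \ref{threshold} is proved. \qed

\appendix
\section{The case of two Fourier modes}\label{bessel}
We prove Proposition \ref{example}. Let $u=\alpha+\beta z$ with $\alpha,\beta>0$, and set $\e:=\alpha\beta$. Then
$$\mathscr J:=L_u+\alpha^2+\beta^2=D+\beta^2(\,\cdot\,|1)1-\e(S+S^*)$$
is a Jacobi matrix. The equation $\mathscr Jf=\lambda f$ reads
\begin{equation}\label{jacobi}
\begin{aligned}
(\beta^2-\lambda)\hat f(0)&=\e\hat f(1)\ ,\\
(n-\lambda)\hat f(n)&=\e\big(\hat f(n-1)+\hat f(n+1)\big)\ ,\qquad n\ge1\ .
\end{aligned}
\end{equation}
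Hence the eigenvalues are simple, and the eigenfunctions satisfy $\hat f(0)\ne0$. We choose them with real Fourier coefficients.

Fix $\eta\in(0,\frac14)$ such that $1+\eta<m$. We let $\beta^2$ vary in $[1-\eta,1+\eta]$, with $\alpha=\e/\beta$ and $\e\in(0,\frac18)$ so small that $\alpha^2+\beta^2<m$. For $\e=0$, the eigenvalues of $\mathscr J$ are $\beta^2,1,2,\dots$ By the min--max principle, the two lowest eigenvalues of $\mathscr J$ therefore satisfy
\begin{equation}\label{gap}
0<\lambda_1-\lambda_0\le\eta+4\e<1\ .
\end{equation}
For $u=\beta z$, we have $(f_0,f_1)=(1,z)$ and $\Delta_u=-1$ if $\beta^2=1-\eta$, while $(f_0,f_1)=(z,1)$ and $\Delta_u=1$ if $\beta^2=1+\eta$. By Lemma \ref{continuity} and the intermediate value theorem, if $\e$ is small enough, we can choose $\beta$ such that $u=\alpha+\beta z$ satisfies
$$\int_0^{2\pi}\Delta_u\,dx=0\ .$$
It is now enough to check that $\Delta_u$ does not vanish identically. We do this by comparing the high Fourier modes of $|G_+|^2$ and $|G_-|^2$.

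Let us say that a sequence $(a_n)$ has \emph{order} $\lambda\in\R$ if
$$a_n\sim C\,\frac{\e^nn^\lambda}{n!}\quad\text{as }n\to\infty\ ,\text{ for some }C\ne0\ .$$
In this case $a_{n+1}/a_n\to0$. Consequently, if $(b_k)_{k\ge0}$ is a bounded sequence whose first nonzero term is $b_r$, then
\begin{equation}\label{order}
\sum_{k\ge0}a_{n+k}b_k\sim a_{n+r}b_r\quad\text{has order }\lambda-r\ .
\end{equation}
The sequence of Bessel functions
$$J_{n-\lambda}(2\e)\sim\frac{\e^{n-\lambda}}{\Gamma(n+1-\lambda)}$$
solves the second line of \eqref{jacobi}, and has order $\lambda$. Two solutions which tend to $0$ are proportional, because their Wronskian is constant. Hence $\hat f_j(n)$ has order $\lambda_j$ for $j=0,1$. Since $\hat f_j(0)\ne0$, \eqref{order} shows that
$$\hat G(n)=\sum_{k\ge0}\hat f_0(n+k)\hat f_1(k)\quad\text{and}\quad\hat G(-n)=\sum_{k\ge0}\hat f_1(n+k)\hat f_0(k)$$
have orders $\lambda_0$ and $\lambda_1$ respectively. As $\hat G(0)=0$, the $n$-th Fourier coefficients of $|G_+|^2$ and $|G_-|^2$ are, for $n\ge0$,
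$$\sum_{k\ge1}\hat G(n+k)\hat G(k)\quad\text{and}\quad\sum_{k\ge1}\hat G(-n-k)\hat G(-k)\ .$$
By \eqref{order} again, their orders belong to $\lambda_0+\Z$ and to $\lambda_1+\Z$ respectively. These two sets are disjoint by \eqref{gap}. Thus $\Delta_u$ is not identically zero. Having mean value $0$, it takes both signs, and $u\in\mathscr O$. \qed

\end{document}
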